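\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[ruled,vlined]{algorithm2e}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Constant Time Parallel Algorithms for Deciding \\
a Fixed First-Order Property \\
in Nowhere Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Constant Time Parallel Algorithms for First-Order Properties}
\institute{}
\maketitle

\begin{abstract}
A fixed first-order property of graphs from a nowhere dense class can be
decided in almost linear sequential time. We show that it can be decided in
constant parallel time: for every $\eps>0$ there is a deterministic constant
time algorithm that uses $O(n^{1+\eps})$ processors of a CRCW PRAM. When the
input is an adjacency matrix, we obtain circuits of constant depth and size
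$O(n^{2+\eps})$. The best general result known to us had logarithmic depth and
was restricted to classes of bounded expansion.

Together with Rossman's lower bound for cliques, this gives a dichotomy that
needs no complexity assumption. A subgraph-closed class has constant depth
circuits for all first-order properties, with size bounded by a polynomial of
fixed degree, if and only if it is nowhere dense.
\end{abstract}

\section{Introduction}

The subject of this paper is parallel computation on nowhere dense graphs. A
class of graphs is \emph{nowhere dense} if, for every $\rho$, some complete
graph cannot be obtained from a subgraph of any of its members by contracting
disjoint connected sets of radius at most $\rho$. Planar graphs and graphs of
bounded degree form such classes. So do graphs with an excluded topological
minor and, more generally, all classes of bounded expansion.

Many parameterized problems ask whether a graph satisfies a first-order
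sentence that depends only on the parameter. Two examples are the existence of
a dominating set of size $k$ and of an induced cycle of length $k$, which Alon
and Gutner \cite{AG} decide in (expected) linear time on graphs with an excluded
minor. We consider a different question, namely how
fast all such problems can be solved in parallel.

\textbf{The Model Checking Problem.} Here we are given a graph $G$ with $n$
vertices and must decide whether it satisfies a fixed sentence $\varphi$. Linear
time algorithms were found for bounded degree \cite{Seese}, for planar graphs
\cite{FG}, and for classes of bounded expansion \cite{DKT}. Grohe, Kreutzer and
Siebertz \cite{GKS} gave an $O(n^{1+\eps})$ time algorithm for every nowhere
dense class; a simpler proof appears in \cite{BGLS}. Among subgraph-closed
classes, no others are fixed-parameter tractable unless $FPT=W[1]$ \cite{DKT}.
Very recently, tractability was extended to all monadically dependent classes
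\cite{DMT}. All these algorithms are sequential.

\textbf{Parallel Algorithms and Circuits.} A sentence with $q$ nested
quantifiers has obvious circuits of constant depth and size $O(n^q)$. The
difficulty is to keep the depth small when the exponent may not depend on the
sentence. In general graphs this is impossible in constant depth, by a theorem
of Rossman \cite{Ros}.

On the positive side, size $f(\varphi)n^{O(1)}$ is achievable with absolutely
bounded depth for graphs of bounded tree-depth \cite{CF}, and with depth
$f(\varphi)$ for graphs of bounded degree \cite{BT}. The work closest to ours is
by Pilipczuk, Siebertz and Toru\'nczyk \cite{PST}. For classes of bounded
expansion they obtain size $f(\varphi)n^{O(1)}$ and depth $f(\varphi)+O(\log n)$.
This leaves two questions: whether nowhere dense classes can be handled, and
whether the depth has to grow with $n$. As far as we know, both have remained
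open, the second even for planar graphs.

\textbf{Our Results.} We answer both questions. For every nowhere dense class,
every sentence and every $\eps>0$, model checking takes constant time on a CRCW
PRAM with $O(n^{1+\eps})$ processors (Theorem \ref{thm:main}). Thus the total
work matches the sequential bound of \cite{GKS}. The algorithm also gives
circuits of constant depth with $O(n^{2+\eps})$ wires, which is almost linear in
the size of the adjacency matrix (Theorem \ref{thm:circuit}).

For a subgraph-closed class that is not nowhere dense, no fixed exponent works
for all sentences (Theorem \ref{thm:lower}). Hence, for constant depth circuits,
the dichotomy of \cite{DKT,GKS} holds unconditionally. The depth in our results
depends on the sentence. By \cite{CF}, this is unavoidable for every
subgraph-closed class of unbounded tree-depth.

\textbf{Techniques.} Alon and Gutner \cite{AG} bound their search trees by two
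observations. First, a sparse graph has few heavy vertices. Second, if vertices
outside a given set are traded for edges between their neighbors in the set, the
result is a minor, and is therefore sparse again. Two similar steps
appear in our neighborhood covers. An argument like the second shows that the
intersection graph of a cover with small overlap is sparse. In its proof,
conflicts are removed by random separation \cite{CCC}, which is also used in
\cite{AG}. A degree count resembling the first then orders this graph in a constant number of
rounds, provided we allow $n^{O(\delta)}$ earlier neighbors per vertex. Merging
clusters along the order doubles the distance that is covered. The radius of the
resulting clusters does not depend on $\delta$. This is essential, since the
radius determines the depth of our recursion, and $\delta$ must be chosen
afterwards.

Several other ingredients are borrowed. Removing all light vertices at once is
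due to Barenboim and Elkin \cite{BE}, and we replace counting by the hashing of
\cite{FKS}. Bounds like that of Lemma \ref{lem:inter} appear in
\cite{HQ,Sparsity}, and the merging step is related to the transitive fraternal
augmentations of \cite{Sparsity}. The recursion on covers and the splitter
strategy come from \cite{GKS}. The restriction of quantifiers to a few balls
follows the method of local types and guards of \cite{DMS}. We prove the
versions that we need.

\section{Preliminaries}

Graphs are finite, simple and undirected. They may carry a fixed number of
\emph{colors}, which are arbitrary sets of vertices. The set of vertices within
distance $r$ of a vertex or a set $A$ is $N_r(A)$. A \emph{cluster} with center
$a$ and radius $\rho$ is a set $X\ni a$ in which every vertex is joined to $a$
by a path of length at most $\rho$ inside $X$. A \emph{depth-$\rho$ minor} is a
subgraph of a graph obtained by contracting disjoint clusters of radius $\rho$.
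The largest ratio of edges to vertices in a depth-$\rho$ minor of $G$ is denoted
by $\nabla_\rho(G)$. We rely on two known properties of nowhere dense classes.

\begin{proposition}\label{prop:dens}
\cite{NO,Sparsity} If $\cC$ is nowhere dense, then for all $\rho$ and
$\delta>0$, every $G\in\cC$ with a sufficiently large number $n$ of vertices
satisfies $\nabla_\rho(G)\le n^\delta$.
\end{proposition}

\begin{proposition}\label{prop:wide}
\cite{NO,Sparsity} If $\cC$ is nowhere dense, then for every $\rho$ there are an
integer $s$ and a function $g$ with the following property. For all $m$, all
$G\in\cC$ and all $A\subseteq V(G)$ with $|A|\ge g(m)$, there are a set $Z$ of
at most $s$ vertices and $m$ vertices of $A-Z$ whose pairwise distances in $G-Z$
exceed $\rho$.
\end{proposition}

Formulas may use equality, adjacency and colors, and we write $\forall$ as
$\neg\exists\neg$. The \emph{rank} of a formula is the nesting depth of its
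quantifiers. For fixed colors, free variables and rank, there are finitely many
formulas up to equivalence, and they have computable normal forms. We refer to
\cite{EF} for this and for Ehrenfeucht--Fra\"{\i}ss\'e games. The statement that
two vertices are within distance $2^j$ is expressible in rank $j$.

From now on we fix a nowhere dense class $\cC$, a sentence $\varphi$ of rank
$q\ge1$, and $0<\eps\le1$. The \emph{theory} of a colored graph, possibly empty,
lists the truth values of all sentences of rank at most $q$. The input graph is
$G\in\cC$. It has $n$ vertices, and $n$ is large, since graphs of bounded size
can be treated by brute force.

Let $t=\lceil n^\delta\rceil$, where $1/\delta$ is an integer to be chosen. A
quantity is \emph{constant} if it is bounded in terms of $\cC$, $\varphi$ and
$\delta$. It is \emph{small} if, for large $n$, it is at most $t^K$ for some $K$
that depends on $\cC$ and $\varphi$ \emph{but not on $\delta$}. Constants,
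$\log n$, and $\nabla_\rho(G)$ for constant $\rho$ are all at most $t$. Only
finitely many exponents $K$ will occur. At the end we choose $\delta$ so that
all the small quantities are at most $n^\eps\le n$.

We describe the algorithm in a simple model that suits both PRAMs and circuits.

\begin{definition}
An array is a sequence of cells, each of which is blank or holds a constant
number of nonnegative integers. It is short if its length and entries are at
most $n$ times a small number. A step is one of the following operations on
short arrays.
\begin{itemize}
\item Every cell updates itself from its position and contents, using a constant
number of comparisons, remainders modulo small numbers, and fixed finite tables.
\item Every cell is replaced by a small number of numbered copies, or two arrays
are concatenated.
\item (Lookup.) Some entries of each cell are designated as its key. Every cell
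of one array receives the contents of the first cell of another array that has
the same key, or learns that there is none.
\end{itemize}
\end{definition}

Our PRAM is the priority CRCW PRAM, with words of $O(\log n)$ bits and memory
that is initially zero. Circuits have negations and AND and OR gates of
unbounded fan-in. Their size is the number of wires.

\begin{lemma}\label{lem:sim}
Let $L\ge n$ bound the lengths and entries of the arrays. A step takes constant
time on a PRAM with $O(L)$ processors and $O(L^2)$ memory. It can also be
performed by a constant depth circuit whose size is $L^2$ times a small number.
\end{lemma}

\begin{proof}
On the PRAM only lookups need an explanation. Each cell of either array writes
its index at the address formed by the first two entries of its key, and
replaces these two entries by the index that won. Repeating this reduces every
key to one entry and preserves equality of keys. The cells of the second array
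then write their indices at their keys, the first one wins, and the cells of the
first array read. Afterwards the cells erase what they wrote.

In a circuit, a comparison has polylogarithmic size and constant depth. A
remainder is read from a table with $L$ times a small number of entries. For a
lookup we compare all pairs of keys. Each asking cell then has $L$ bits and
needs the first that equals one. We compute the OR over every dyadic interval,
and from these the OR over every prefix, using $O(L\log L)$ wires. This
identifies the cell to be read.
\qed
\end{proof}

A graph is stored as an array of vertices, named by their positions, and an
array containing every edge in both directions. Blanks and repeated edges are
allowed. By lookups, an edge can read the data of its ends, and a vertex can
read the data of one incident edge with a prescribed property. A breadth-first
search to constant depth therefore takes a constant number of steps. It gives
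every vertex that it reaches a shortest path to a source. A \emph{small list}
for every vertex means a fixed small number of cells per vertex, some of which
may be blank or repeated.

\section{Algorithms for Neighborhood Covers}

\subsection{Ordering a Sparse Graph}

Constant depth circuits cannot count exactly, but the following rough test for
heavy vertices is enough.

\begin{lemma}\label{lem:order}
Let $\Gamma$ be a graph stored in short arrays, and let $d\ge1$ be a given small
integer with $\nabla_0(\Gamma)\le d$. In a constant number of steps we can find
a linear order of $V(\Gamma)$ and, for every vertex, a small list of its earlier
neighbors.
\end{lemma}

\begin{proof}
Put $T=2dt$ and $M=T^2t$. Call $p\in\{1,\ldots,M\}$ \emph{good} for a set $A$ of
names if its elements are distinct modulo $p$. If $|A|\le T$, then a good $p$
exists. Indeed, names are at most $n^2$, so the product of all positive
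differences in $A$ is at most $n^{T^2}<2^M$. On the other hand, the least common
multiple of $1,\ldots,M$ is at least $2^M$ for $M\ge7$ \cite{Nair}. Hence some
$p\le M$ divides none of the differences.

We work in rounds. In each round we remove every remaining vertex $v$ whose set
of remaining neighbors has a good $p$. To test this, create a cell with key
$(v,p,u\bmod p)$ and value $u$ for every remaining edge $(v,u)$ and every
$p\le M$. Each such cell looks up its own key, and reports that $p$ is bad for
$v$ if it receives a different value. Two more lookups give $v$ a good $p$, if
there is one. In that case $v$ looks up the keys $(v,p,i)$ for $0\le i<M$, and
thus lists all its remaining neighbors.

A vertex that survives a round has degree more than $2dt$ in a graph of average
degree at most $2d$. So at most a $1/t$ fraction of the vertices survive, and
after $2/\delta+1$ rounds none is left. Order the vertices by decreasing round
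of removal, breaking ties by name. The list of $v$ contains all its earlier
neighbors, and we blank out the others. The arrays of a round are discarded when
it ends, so their lengths do not grow with the number of rounds.
\qed
\end{proof}

\subsection{Intersection Graphs of Clusters}

The next lemma trades a vertex that lies in two clusters for an edge between
them. Randomness appears only in the proof.

\begin{lemma}\label{lem:inter}
Let $X_a$, $a\in V(H)$, be clusters of radius $\rho$ in a graph $H$, where $X_a$
has center $a$ and every vertex lies in at most $D$ clusters. Let $\Gamma$ be
the graph on $V(H)$ in which distinct $a,b$ are adjacent if
$X_a\cap X_b\ne\emptyset$. Then
$\nabla_0(\Gamma)\le 8(\rho+1)D\cdot\nabla_\rho(H)$.
\end{lemma}

\begin{proof}
Fix $A\subseteq V(H)$ and let $E$ be the edge set of $\Gamma[A]$. For each
$e=ab\in E$, choose paths of length at most $\rho$ from $a$ inside $X_a$ and
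from $b$ inside $X_b$ that have a common vertex, with the least possible total
length. They share only their last vertex. As $a\ne b$, one of them has positive
length, and we delete the last vertex from that one. This gives disjoint paths
$Q_{e,a}\subseteq X_a$ and $Q_{e,b}\subseteq X_b$ that start at $a$ and $b$ and
are joined by an edge. Together they meet at most $k=2(\rho+1)D$ clusters.

Select every element of $A$ independently with probability $1/k$. An edge $e=ab$
\emph{survives} if $a$ and $b$ are selected and no other selected $c$ has $X_c$
meeting $Q_{e,a}\cup Q_{e,b}$. This has probability at least
$k^{-2}(1-1/k)^k\ge 1/(4k^2)$.

For each end $a$ of a surviving edge, let $B_a$ be the union of the paths
$Q_{e,a}$ over the surviving edges $e$ at $a$. It is a cluster of radius $\rho$,
and we claim that these clusters are disjoint. Suppose that $x$ lies on both
$Q_{e,a}$ and $Q_{e',b}$, where $a\ne b$ and $e,e'$ survive. Then $x\in X_b$, so
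$b$ is an end of $e$. In the same way $a$ is an end of $e'$. Thus $e=e'=ab$,
although the two paths of this edge are disjoint.

The surviving edges therefore form a depth-$\rho$ minor of $H$, and their number
is at most $\nabla_\rho(H)$ times the number of selected elements. Taking
expectations gives $|E|/(4k^2)\le\nabla_\rho(H)|A|/k$.
\qed
\end{proof}

\subsection{Building the Cover}

Put $R=2^q$ and $\rho_0=3^{q+1}$.

\begin{theorem}\label{thm:cover}
Let $H$ be a disjoint union of subgraphs of $G$, stored in short arrays. In a
constant number of steps we can find clusters $Y_a$, $a\in V(H)$, with center
$a$ and radius $\rho_0$, and a map $h:V(H)\to V(H)$, such that
$N_R(v)\subseteq Y_{h(v)}$ for every $v$. The clusters are given by a small
list, for each vertex, of the centers of the clusters that contain it.
\end{theorem}

\begin{proof}
Note that $\nabla_\rho(H)\le\nabla_\rho(G)\le t$ for $\rho\le\rho_0$. We
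construct families of clusters $X^i_a$ of radius $3^i$, given by small lists
$W_i(v)=\{a:v\in X_a^i\}$. In the $i$-th family, any two vertices within
distance $2^i$ will lie in a common cluster. For $i=0$, apply Lemma
\ref{lem:order} to $H$, and let $W_0(v)$ consist of $v$ and its earlier
neighbors.

Given the $i$-th family, let $\Gamma$ be its intersection graph. Its edges are
the pairs of distinct elements in the lists $W_i(v)$, so they fit in a short
array. By Lemma \ref{lem:inter} we have a small bound on $\nabla_0(\Gamma)$, and
we order $\Gamma$ by Lemma \ref{lem:order}. Let $W_{i+1}(v)$ consist of the
elements of $W_i(v)$ and their earlier neighbors in $\Gamma$. This is again a
small list. Equivalently, $X_a^{i+1}$ is the union of $X_a^i$ and all later
clusters that intersect it. It is thus a cluster with center $a$ and radius
$3^{i+1}$.

Let $a$ be the earliest element of $W_i(v)$, found by comparing all pairs in the
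list. Every other cluster of the $i$-th family that contains $v$ is later than
$X_a^i$ and intersects it. These clusters and $X_a^i$ cover $N_{2^i}(v)$, so
$$
N_{2^i}(v)\subseteq X^{i+1}_a .
$$
Two vertices within distance $2^{i+1}$ lie in $N_{2^i}(v)$ for some $v$, which
completes the induction. We take $Y_a=X_a^{q+1}$, and let $h(v)$ be the earliest
element of $W_q(v)$. The number of stages depends only on $q$, so the exponent
of $t$ in the final list length does not depend on $\delta$.
\qed
\end{proof}

\section{Algorithms for the Model Checking Problem}

\subsection{Reduction to Graphs of Bounded Radius}\label{sec:reduce}

Let $H$ be a nonempty colored graph with clusters $Y_a$ and a map $h$ as in
Theorem \ref{thm:cover}. The \emph{core} of $Y_a$ is $h^{-1}(a)$. Two vertices
$v,v'$ have the same \emph{kind} if $v$ in $H[Y_{h(v)}]$ and $v'$ in
$H[Y_{h(v')}]$ satisfy the same formulas of rank $q-1$. The number of possible
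kinds is bounded in terms of $q$ and the number of colors, and each kind is
described by one formula of rank $q-1$.

\begin{lemma}\label{lem:swap}
Let $b,b'$ have the same kind and be at distance more than $R$ from each other
and from every entry of a tuple $\bar w$. Then $(\bar w,b)$ and $(\bar w,b')$
satisfy the same formulas of rank $q-1$ in $H$.
\end{lemma}

\begin{proof}
Let $m=q-1$, $Y=Y_{h(b)}$ and $Y'=Y_{h(b')}$. We give a winning strategy for
Duplicator in the $m$-round game on two copies of $H$. She maintains tuples
$\bar u,\bar u',\bar w$, and matches $(\bar u,\bar u',\bar w)$ in the first copy
with $(\bar u',\bar u,\bar w)$ in the second. Initially $\bar u=(b)$ and
$\bar u'=(b')$. With $j$ rounds left, the following conditions hold.
\begin{itemize}
\item The tuple $\bar u$ in $H[Y]$ and the tuple $\bar u'$ in $H[Y']$ satisfy
the same formulas of rank $j$.
\item The entries of $\bar u$ are within distance $2^m-2^j$ of $b$, and those of
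$\bar u'$ are within this distance of $b'$.
\item The entries of $\bar w$ are at distance more than $2^j$ from those of
$\bar u$ and $\bar u'$.
\end{itemize}
Let Spoiler choose $x$ in either copy. Suppose that $x$ is within distance
$2^{j-1}$ of some $u_i$. A shortest path between them lies in
$N_R(b)\subseteq Y$. By the first condition there is $x'\in Y'$ such that
$(\bar u,x)$ and $(\bar u',x')$ satisfy the same formulas of rank $j-1$ in
$H[Y]$ and $H[Y']$. In particular, $x'$ is within distance $2^{j-1}$ of $u_i'$.
Duplicator answers $x'$, appends $x$ to $\bar u$, and appends $x'$ to $\bar u'$.
The case where $x$ is within distance $2^{j-1}$ of $\bar u'$ is symmetric. In
the remaining case she answers $x$ and appends it to $\bar w$. In all cases the
three conditions hold for $j-1$.

At the end, $\bar u$ and $\bar u'$ induce isomorphic colored graphs under the
matching. They are at distance at least $R+1-2(2^m-1)=3$ from each other, and at
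distance at least $2$ from $\bar w$. So the matching is a partial isomorphism.
\qed
\end{proof}

Say that $a$ \emph{offers} a kind if the core of $Y_a$ contains a vertex of this
kind. This is determined by the theory of $H[Y_a]$ with the core as an extra
color. Put
$$
\sigma=2(\rho_0+R),\qquad \gamma_i=\rho_0+\sigma+(i-1)R,\qquad
\Lambda=2\gamma_q+1,\qquad \rho=2^q\Lambda+\gamma_q .
$$
These numbers depend only on $q$, and not on the number of colors. For every
kind, greedily choose vertices that offer it and have pairwise distances more
than $\sigma$. Stop when $q+1$ have been chosen or no further choice is
possible. The chosen vertices are the \emph{landmarks}, and $P$ is the set of
all of them. We label each landmark by its kind and the time at which it was
chosen.

\begin{lemma}\label{lem:land}
For $p\in P$, let $H_p$ be $H[N_\rho(p)]$ with an extra color for each of the
sets $N_{\gamma_i}(p')$, where $p'\in P$ and $1\le i\le q$. The theory of $H$
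can be computed from the theories of the graphs $H_p$ and the list of pairs of
landmarks that are within distance $\Lambda$.
\end{lemma}

\begin{proof}
We first show that a quantifier at nesting depth $k+1\le q$ may be restricted to
$N_{\gamma_{k+1}}(P)$. Let the enclosing quantifiers have values
$\bar w=(w_1,\ldots,w_k)$ with $w_i\in N_{\gamma_i}(P)$, and let $b$ be any
vertex. It suffices to find $b'\in N_{\gamma_{k+1}}(P)$ such that $(\bar w,b)$
and $(\bar w,b')$ satisfy the same formulas of rank $q-1$.

If $b$ is within distance $R$ of some $w_i$, take $b'=b$. If at most $q$
landmarks were chosen for the kind of $b$, then $h(b)$ is within distance
$\sigma$ of one of them. Hence $b\in N_{\gamma_1}(P)$, and again we take $b'=b$.
Otherwise $q+1$ landmarks were chosen for this kind. Each of the at most $q$
vertices $w_1,\ldots,w_k,b$ is within distance $\rho_0+R$ of at most one of
them, so one such landmark $p$ is farther than $\rho_0+R$ from all these
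vertices. The core of $Y_p$ contains a vertex $b'\in N_{\rho_0}(p)$ of the same
kind as $b$, and Lemma \ref{lem:swap} applies.

Now take a sentence of rank at most $q$. By what we have shown, its truth value
in $H$ is unchanged if each $\exists x\,\chi$ at depth $i$ is replaced by
$\bigvee_{p\in P}\exists x\in N_{\gamma_i}(p)\,\chi$. In the new sentence every
variable is attached to a landmark and ranges within distance $\gamma_q$ of it.
The \emph{spread} of a formula is the largest distance in $H$ between landmarks
attached to its variables, free or bound. We claim that every subformula of rank
$m$ can be rewritten as a Boolean combination of formulas of rank at most $m$
and spread at most $2^m\Lambda$.

An atom $x=y$ or $E(x,y)$ whose landmarks are farther apart than $\Lambda$ is
false, and we replace it by this value. The other atoms have spread at most
$\Lambda$. Boolean connectives need no treatment. For
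$\exists x\in N_{\gamma_i}(p)\,\chi$, rewrite $\chi$ by induction, put the
result in disjunctive normal form, and distribute the quantifier over the
disjunction. Then move out of its scope all conjuncts in which $x$ is not free.
Each remaining conjunct involves the landmark $p$ and has spread at most
$2^{m-1}\Lambda$. Together they have spread at most $2^m\Lambda$, which proves
the claim.

The rewriting uses only the labels of the landmarks and the given list of pairs.
It yields a Boolean combination of sentences of rank at most $q$ and spread at
most $2^q\Lambda$. If $p$ is any landmark of one of these sentences, then all
its quantifiers range over subsets of $N_\rho(p)$ that are colors of $H_p$. Its
truth value can therefore be read from the theory of $H_p$.
\qed
\end{proof}

\subsection{The Depth of the Recursion}

A \emph{piece} is a colored induced subgraph $K$ of $G$ whose vertex set is a
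cluster of radius $\rho$, with a specified center. The graphs $H[Y_a]$ and $H_p$
are pieces whenever $H$ is an induced subgraph of $G$. We make progress on a
piece by deleting a few of its vertices.

\begin{lemma}\label{lem:delete}
Let $S=\{s_1,\ldots,s_m\}\subseteq V(K)$, and let $K'$ be $K-S$ with $m$ extra
colors that mark the neighbors of $s_1,\ldots,s_m$. The theory of $K$ can be
computed from the theory of $K'$ and the colored graph $K[S]$.
\end{lemma}

\begin{proof}
Replace each $\exists x\,\chi(x)$ by
$\chi(s_1)\vee\cdots\vee\chi(s_m)\vee\exists x\,\chi(x)$, where the new
quantifier ranges over $K-S$. An atom that mentions some $s_i$ becomes a truth
value or one of the new colors. The rank does not increase.
\qed
\end{proof}

A \emph{chain} is a sequence of pieces $K_1,K_2,\ldots$ with centers
$c_1,c_2,\ldots$ of the following form. Every $v\in V(K_i)$ has a fixed path
$\pi_i(v)$ of length at most $\rho$ to $c_i$ in $K_i$, and
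$V(K_{i+1})\subseteq V(K_i)-S_i$, where
\begin{equation}\label{eq:S}
S_i=V(K_i)\cap\Big(\{c_i\}\cup\bigcup_{j<i}V(\pi_j(c_i))\Big).
\end{equation}

\begin{lemma}\label{lem:chain}
There is a number $\ell$, depending only on $\cC$ and $q$, such that every chain
has fewer than $\ell$ pieces.
\end{lemma}

\begin{proof}
Take $s$ and $g$ from Proposition \ref{prop:wide}, and let $\ell=g(2s+2)$. The
centers of a chain are distinct. If there are $\ell$ of them, then there are a
set $Z$ with $|Z|\le s$ and indices $i_1<\cdots<i_{2s+2}$ whose centers are
pairwise farther apart than $\rho$ in $G-Z$. Each of the $s+1$ paths
$\pi_{i_1}(c_{i_2}),\pi_{i_3}(c_{i_4}),\ldots$ must meet $Z$. But $\pi_j(c_i)$
lies in $K_j$ and, by (\ref{eq:S}), avoids every piece after $K_i$. These paths
are therefore disjoint, which is a contradiction.
\qed
\end{proof}

\subsection{The Parallel Algorithm}

\begin{theorem}\label{thm:main}
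For every nowhere dense class $\cC$, first-order sentence $\varphi$ and
$\eps>0$, there is a deterministic algorithm that, given the list of edges of a
graph $G\in\cC$ with $n$ vertices, decides whether $G$ satisfies $\varphi$ in
constant time on a priority CRCW PRAM with $O(n^{1+\eps})$ processors.
\end{theorem}

\begin{proof}
An \emph{instance} at depth $j$ is a colored graph $K_j-S_j$, where
$K_1,\ldots,K_j$ is a chain. The only instance at depth $0$ is $G$. A
\emph{batch} is a disjoint union of instances at the same depth, stored as one
graph. Each of its vertices $v$ stores the identifier of its instance, its name
in $G$, its colors, and the paths $\pi_1(v),\ldots,\pi_j(v)$ as lists of names
in $G$. Algorithm \ref{alg} gives every vertex the theory of its instance. We
start it on $G$, whose at most $nt$ edges fit in a short array.

By Lemma \ref{lem:chain} a batch at depth $\ell$ has no vertices, so the
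recursion can stop there. Correctness follows by downward induction on the
depth, from Lemmas \ref{lem:land} and \ref{lem:delete}. The number of colors
grows with the depth, but $\rho$ and $\ell$ do not depend on it. Hence the
numbers of colors, kinds and landmarks per instance are constant throughout. So
is the size of the sets $S_i$. The computations in the two lemmas are thus
performed by fixed finite tables.

It remains to implement a call in a constant number of steps, apart from its two
recursive calls. The cover is built for the whole batch by Theorem
\ref{thm:cover}. Clusters are connected, so each lies within one instance. To
choose one more landmark in every instance, each vertex uses the identifier of
its instance to look up the first eligible vertex. A breadth-first search from
the new landmarks then updates eligibility. Searches to depth $\rho$, one for
each label, give the sets $N_\rho(p)$, the extra colors, and the pairs of
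landmarks within distance $\Lambda$.

In both families of pieces, a piece is identified by the name $a$ of its center
in the current batch, and every vertex $v$ has a small list of the pieces that
contain it. The new vertex array has a cell $(v,a)$ for each element of this
list, with repetitions removed by a lookup. Each edge $(u,v)$ is copied once for
each piece $a$ in the list of $u$, and the copy looks up $(u,a)$ and $(v,a)$. It
is kept if both exist. A search from all the centers gives the paths
$\pi_{j+1}(v)$.

Each vertex of a piece then looks up the paths stored at the center. By
(\ref{eq:S}) these tell it whether it belongs to $S_{j+1}$, and we number the
elements of $S_{j+1}$ by their first positions in this constant-length list. A
constant number of lookups produces the new colors and the graph induced by
$S_{j+1}$. After the recursive call, a piece obtains the theory of what was left
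of it by looking up its identifier. If the lookup fails, it uses the theory of
the empty graph.

The recursion has depth $\ell$ and branches into two calls, so the total number
of steps is constant. Each level multiplies the lengths of the arrays by a small
number, and $\ell$ does not depend on $\delta$. Thus all lengths and entries are
at most $nt^K$, with $K$ independent of $\delta$. Choose $\delta<\eps/(2K)$ and
apply Lemma \ref{lem:sim}. The PRAM finds $t$ in constant time by testing all
candidates up to $n$ in parallel.
\qed
\end{proof}

\begin{algorithm}
\DontPrintSemicolon
\KwIn{A batch $\cB$ of instances at depth $j$}
\KwOut{The theory of every nonempty instance in $\cB$}
\If{$j=\ell$}{\Return}
Compute the clusters $Y_a$ and the map $h$ by Theorem \ref{thm:cover}\;
\For{$i=1,2$}{
  \eIf{$i=1$}{
    $\cF\leftarrow$ all pieces $H[Y_a]$, $H\in\cB$, with their cores colored\;
  }{
    Choose the landmarks of every $H\in\cB$, using the theories found for $i=1$\;
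    $\cF\leftarrow$ all pieces $H_p$, where $H\in\cB$ and $p$ is a landmark of $H$\;
  }
  In every piece of $\cF$, compute the paths $\pi_{j+1}$ and the set $S_{j+1}$\;
  Form a batch $\cB'$ by deleting these sets and coloring their neighbors\;
  $Theories(\cB',j+1)$\;
  Obtain the theories of the pieces of $\cF$ by Lemma \ref{lem:delete}\;
}
\Return the theories given by Lemma \ref{lem:land}\;
\caption{$Theories(\cB,j)$}\label{alg}
\end{algorithm}

If the bounds in Propositions \ref{prop:dens} and \ref{prop:wide} are computable
for $\cC$, then the program and its running time can be computed from $\varphi$
and $\eps$.

\section{Circuits of Constant Depth}

\subsection{Nowhere Dense Classes}

A circuit receives the adjacency matrix of a graph on $\{1,\ldots,n\}$. It is
required to be correct only on graphs isomorphic to members of the class.

\begin{theorem}\label{thm:circuit}
For every nowhere dense class $\cC$, first-order sentence $\varphi$ and
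$\eps>0$, there are circuits of constant depth and size $O(n^{2+\eps})$ that
decide $\varphi$ on the $n$-vertex graphs of $\cC$.
\end{theorem}

\begin{proof}
We first convert the matrix into a short array of edges, by carrying out the
rounds of Lemma \ref{lem:order} directly on the matrix, with $d=t$. For fixed
$v$ and $p$, the partition of row $v$ into residue classes modulo $p$ is built
into the circuit. A class contains two remaining neighbors of $v$ exactly when,
for some binary position, it contains a remaining neighbor with digit $0$ and
one with digit $1$ in that position. If it contains just one, the digits of its
name are given by the same OR gates. This takes $O(n\log n)$ wires for each pair
$(v,p)$. Selecting the least good $p$ for $v$ takes a small number of additional
wires.

We obtain the lists of earlier neighbors, and hence a short array of edges, in
constant depth and with size $n^2$ times a small number. By Lemma \ref{lem:sim},
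the steps of Algorithm \ref{alg} have circuits within the same bounds. A
sufficiently small $\delta$ gives the result.
\qed
\end{proof}

\subsection{Other Subgraph-Closed Classes}

The converse is the usual reduction from the clique problem \cite{DKT}, combined
with an unconditional lower bound. It uses the following two results.

\begin{proposition}\label{prop:sub}
\cite{DKT,NO} If a subgraph-closed class is not nowhere dense, then for some
$r\ge0$ it contains every graph obtained from a complete graph by subdividing
each edge exactly $r$ times.
\end{proposition}

\begin{proposition}\label{prop:ros}
\cite{Ros} For fixed $k\ge4$, circuits of constant depth and size $O(m^{k/4})$
cannot decide whether a graph with $m$ vertices contains $K_k$.
\end{proposition}

\begin{theorem}\label{thm:lower}
For a subgraph-closed class $\cC$ the following are equivalent.
\begin{enumerate}
\item The class $\cC$ is nowhere dense.
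\item For every $\eps>0$, every first-order sentence has constant depth circuits
of size $O(n^{2+\eps})$ on $\cC$.
\item There is an integer $c\ge1$ such that every first-order sentence has
constant depth circuits of size $O(n^c)$ on $\cC$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:circuit}, the first statement implies the second, which
clearly implies the third. Suppose that the third holds and the first fails.
Take $r$ from Proposition \ref{prop:sub} and put $k=8c$. Let $\psi$ state that
there are $k$ distinct vertices of degree at least $3$, every two of which are
joined by a path of length $r+1$.

Given a graph $F$ with $m$ vertices, take the $r$-subdivision of $K_m$ and delete
the edges of every path that corresponds to a non-edge of $F$. The resulting
graph belongs to $\cC$ and has $n=m+r\binom m2$ vertices. It satisfies $\psi$ if
and only if $F$ contains $K_k$. Each entry of its adjacency matrix is either
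zero or a fixed entry of the matrix of $F$. The circuits for $\psi$ therefore
detect $K_k$ in constant depth and size $O(m^{2c})=O(m^{k/4})$, contrary to
Proposition \ref{prop:ros}.
\qed
\end{proof}

\section{Concluding Remarks}

\begin{itemize}
\item Theorem \ref{thm:lower} settles the question for subgraph-closed classes.
For hereditary classes, the sequential boundary is monadic dependence
\cite{DMT}. It would be interesting to know whether these classes also have
constant depth circuits with a fixed exponent. Our covers do not apply to them,
because Lemma \ref{lem:order} needs a sparse graph.
\item Evaluating our circuits recursively takes space $f(\varphi)\log n$. We do
not know whether space $f(\varphi)+O(\log n)$ suffices on all nowhere dense
classes, or even on all classes of bounded expansion.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AG} N. Alon and S. Gutner. Linear time algorithms for finding a
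dominating set of fixed size in degenerated graphs. \emph{Algorithmica},
54(4):544--556, 2009.

\bibitem{BT} M. Bannach and T. Tantau. Parallel multivariate meta-theorems. In
\emph{IPEC}, 2016.

\bibitem{BE} L. Barenboim and M. Elkin. Sublogarithmic distributed MIS algorithm
for sparse graphs using Nash-Williams decomposition. \emph{Distributed
Computing}, 22:363--379, 2010.

\bibitem{BGLS} S. van Bergerem, M. Grohe, C. Lenz, and N. Schweikardt. A
rank-preserving Gaifman normal form for first-order logic on weighted
structures. arXiv:2609.37337, 2026.

\bibitem{CCC} L. Cai, S. M. Chan, and S. O. Chan. Random separation: a new
method for solving fixed-cardinality optimization problems. In \emph{IWPEC},
2006.

\bibitem{CF} Y. Chen and J. Flum. Tree-depth, quantifier elimination, and
quantifier rank. In \emph{LICS}, 2018.

\bibitem{DMS} J. Dreier, N. M\"ahlmann, and S. Siebertz. First-order model
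checking on structurally sparse graph classes. In \emph{STOC}, 2023.

\bibitem{DMT} J. Dreier, N. M\"ahlmann, and S. Toru\'nczyk. First-order model
checking on monadically dependent graph classes. arXiv:2611.08143, 2026.

\bibitem{DKT} Z. Dvo\v{r}\'ak, D. Kr\'al', and R. Thomas. Testing first-order
properties for subclasses of sparse graphs. \emph{J. ACM}, 60(5), 2013.

\bibitem{EF} H.-D. Ebbinghaus and J. Flum. \emph{Finite Model Theory}. Springer,
1999.

\bibitem{FKS} M. L. Fredman, J. Koml\'os, and E. Szemer\'edi. Storing a sparse
table with $O(1)$ worst case access time. \emph{J. ACM}, 31(3):538--544, 1984.

\bibitem{FG} M. Frick and M. Grohe. Deciding first-order properties of locally
tree-decomposable structures. \emph{J. ACM}, 48(6):1184--1206, 2001.

\bibitem{GKS} M. Grohe, S. Kreutzer, and S. Siebertz. Deciding first-order
properties of nowhere dense graphs. \emph{J. ACM}, 64(3), 2017.

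\bibitem{HQ} S. Har-Peled and K. Quanrud. Approximation algorithms for
polynomial-expansion and low-density graphs. \emph{SIAM J. Comput.}, 46(6),
2017.

\bibitem{Nair} M. Nair. On Chebyshev-type inequalities for primes. \emph{Amer.
Math. Monthly}, 89(2):126--129, 1982.

\bibitem{NO} J. Ne\v{s}et\v{r}il and P. Ossona de Mendez. On nowhere dense
graphs. \emph{European J. Combin.}, 32(4):600--617, 2011.

\bibitem{Sparsity} J. Ne\v{s}et\v{r}il and P. Ossona de Mendez. \emph{Sparsity:
Graphs, Structures, and Algorithms}. Springer, 2012.

\bibitem{PST} Mi. Pilipczuk, S. Siebertz, and S. Toru\'nczyk. Parameterized
circuit complexity of model-checking on sparse structures. In \emph{LICS}, 2018.

\bibitem{Ros} B. Rossman. On the constant-depth complexity of $k$-clique. In
\emph{STOC}, 2008.

\bibitem{Seese} D. Seese. Linear time computable problems and first-order
descriptions. \emph{Math. Structures Comput. Sci.}, 6(6):505--526, 1996.

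\end{thebibliography}

\end{document}
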